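\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{\bf On the invertibility of random geometric graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
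\maketitle

\begin{abstract}
Let $A_n$ be the adjacency matrix of the geometric graph with distance parameter $r_n$ on $n$ independent uniform points of the flat $d$-torus, $d\ge2$. We determine the threshold for $A_n$ to be invertible. It lies at average degree of order $n^{1/4}$ if $d=2$, and of order $n^{1/(2d+1)}$ if $d\ge3$, far above the connectivity threshold. At the threshold the nullity of $A_n$ is asymptotically Poisson with an explicit mean. Below the threshold we prove a law of large numbers for the nullity, valid down to polylogarithmic degree. The dominant null vectors are supported on six vertices if $d=2$, on four vertices if $d\ge4$, and on four or six vertices if $d=3$. The main tool is an anti-concentration estimate that holds simultaneously for all linear combinations of the indicators of balls centred at the sample points.
\end{abstract}

\tableofcontents

\section{Introduction}

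Let $d\ge2$, and let $\X_n$ consist of $n$ independent uniform points in the torus $\R^d/\Z^d$. The \emph{random geometric graph} $G(\X_n,r_n)$ joins two of these points when their Euclidean distance is at most $r_n$; see \cite{Pen}. We assume throughout that $0<r_n\le1/100$, and we put
\[
\la_n:=nr_n^d .
\]
The average degree is then asymptotic to $\theta_d\la_n$, where $\theta_d$ is the volume of the unit ball in $\R^d$.

We study the adjacency matrix $A_n$ of this graph and its \emph{nullity} $D_n:=\dim\ker A_n$ over $\R$. The basic question is how large $\la_n$ must be for $A_n$ to be invertible with high probability, that is, with probability tending to one.

For the Erd\H os--R\'enyi graph, the last obstructions to invertibility are isolated vertices, so invertibility and connectivity have the same threshold \cite{CV}. Isolated vertices also govern the connectivity of $G(\X_n,r_n)$, and they disappear when $\la_n$ is of order $\log n$ \cite{Pen}. We show that $A_n$ nevertheless remains singular until $\la_n$ reaches a certain power of $n$.

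Our results involve two positive constants. Let $f_1,f_2,f_3\in\R^d$ be unit vectors with sum zero, read indices modulo $3$, and write $x_+:=\max(x,0)$. Set
\begin{align}
c_d'&:=\frac{d\theta_d}{24}\int_{(\R^{d-1})^2}(h_1\cdot h_2)_+^3\,
 e^{-2\theta_{d-1}(|h_1|+|h_2|)}\,dh, \label{e:c4}\\
c_d''&:=\frac{d(d-1)\theta_d\theta_{d-1}}{6}\Big(\frac{\sqrt3}{2}\Big)^{d-3}\nonumber\\
&\qquad\times\sum_{\chi}\int_{(\R^d)^3}\prod_{i=1}^3
 \Big(\min(\chi_if_i\cdot h_i,\ \chi_if_i\cdot h_{i+1})_+\,e^{-2\theta_{d-1}|h_i|}\Big)\,dh, \label{e:c6}
\end{align}
where the sum is over $\chi\in\{-1,1\}^3$ with $\chi_1\chi_2\chi_3=-1$. Define
\begin{equation}\label{e:mu}
a:=\min(3d-2,\,2d+1),\qquad
\mu_n:=\big(c_d'\one\{d\ge3\}+c_d''\one\{d\le3\}\big)\,n\la_n^{-a}.
\end{equation}
Thus $a=4$ if $d=2$, and $a=2d+1$ if $d\ge3$.

\begin{theorem}[The threshold for invertibility]\label{t:main}
Let $d\ge2$.

(a) If $\mu_n\to\infty$, then $D_n\to\infty$ in probability. In particular, $A_n$ is singular with high probability.

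(b) If $\mu_n\to\mu\in[0,\infty)$, then $D_n$ converges in distribution to a Poisson variable with mean $\mu$. In particular,
\[
\PP[A_n\text{ is invertible}]\to e^{-\mu}.
\]
Hence $A_n$ is invertible with high probability if and only if $\la_n/n^{1/a}\to\infty$.
\end{theorem}

In the plane, for example, the threshold is at $r_n\asymp n^{-3/8}$, whereas connectivity sets in at $r_n\asymp(\log n/n)^{1/2}$. Section \ref{s:results} describes the null vectors that are responsible, and gives the asymptotics of $D_n$ below the threshold.

The singularity problem for discrete random matrices goes back to Koml\'os \cite{Kom}. Costello, Tao and Vu \cite{CTV} proved that random symmetric Bernoulli matrices are invertible with high probability, and Costello and Vu \cite{CV} found the threshold for $G(n,p)$. For random regular graphs see M\'esz\'aros \cite{Mes}, Huang \cite{Hua} and Lei \cite{Lei}. For random geometric graphs, there are limit theorems for the spectral measure \cite{Bor} and for linear eigenvalue statistics \cite{HNO}. The work closest to ours is that of Nyberg, Gross and Bassler \cite{NGB} and of Dettmann and Knight \cite{DK}, who relate peaks in the spectrum to vertices with identical neighbourhoods. Two such vertices give the adjacency eigenvalue $-1$ if they are adjacent, and $0$ if they are not. We know of no earlier determination of the invertibility threshold, even of its order, in any fixed dimension $d\ge2$.

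The problem has two difficulties that are absent for $G(n,p)$. First, a row of $A_n$ is determined by only $d$ real parameters once the other points are given, so its entries are very strongly dependent. Second, a null vector might be supported on all the vertices in some region, of any size. Such a vector has too many degrees of freedom for a union bound, yet a new random vertex is unlikely to land near it. Section \ref{ss:overview} explains how we deal with these points. The recurring symbols are listed in an appendix.

\section{Statement of results}\label{s:results}

From now on we rescale space by $L:=1/r_n\ge100$ and write $\la$ for $\la_n$. Thus $\X_n=\{X_1,\dots,X_n\}$ is a uniform sample in $\T:=\R^d/L\Z^d$, we have $n=\la L^d$, and distinct points are adjacent, written $x\sim y$, if $|x-y|\le1$. We write $B(x,r)$ for a closed ball, $S(x)$ for the unit sphere about $x$, $o$ for the origin and $|E|$ for the volume of a set $E$. The letters $c,C$ denote positive constants that may change from line to line and depend only on $d$ unless we say otherwise.

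For finite $\X\subset\T$, let $A(\X)$ be the adjacency matrix. For $v\in\R^\X$ define
\[
u_v(y):=\sum_{x\in\X}v_x\one\{|x-y|\le1\},\qquad
Z(v):=\{y\in\T:u_v(y)=0\},\qquad W(v):=\T\setminus Z(v).
\]
Then
\begin{equation}\label{e:uv}
u_v(x)=v_x+(A(\X)v)_x,\qquad x\in\X .
\end{equation}
We call $v$ \emph{null} if $A(\X)v=0$, and \emph{almost null} if $A(\X)v$ has at most one non-zero coordinate.

\subsection{Results on the nullity}

\begin{definition}\label{d:motif}
Suppose that $\la$ is large. A \emph{pair} is a set of two sample points at distance at most $\la^{-3/4}$.

A \emph{4-motif} is the union of disjoint pairs $\{x_1,y_1\}$, $\{x_2,y_2\}$ such that
\begin{equation}\label{e:cross}
x_1\sim x_2,\qquad y_1\sim y_2,\qquad x_1\not\sim y_2,\qquad y_1\not\sim x_2 .
\end{equation}
Its vector equals $1$ at $x_1,x_2$, equals $-1$ at $y_1,y_2$, and vanishes elsewhere.

A \emph{6-motif} is the union of disjoint pairs $\{x_i,y_i\}$, $i\in\Z/3\Z$, for which there are signs $\chi_i$ with $\chi_1\chi_2\chi_3=-1$ and the following property. Between the $i$th and $(i+1)$th pairs, $y_ix_{i+1}$ is the only edge if $\chi_i=1$, and the only non-edge if $\chi_i=-1$. Its vector is given by $v_{x_1}=1$, $v_{y_i}=-v_{x_i}$ and $v_{x_{i+1}}=\chi_iv_{y_i}$, and vanishes elsewhere.

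A motif is an \emph{obstruction} if its vector is null. Let $N_n$ be the number of obstructions that are disjoint from all other obstructions.
\end{definition}

The vector $v$ of a motif is defined up to sign. One checks directly that $A_nv$ vanishes on the motif. So a motif is an obstruction exactly when $W(v)$ contains no other sample point. Clearly $D_n\ge N_n$.

The next two results assume that
\begin{equation}\label{e:polylog}
\la\ge(\log n)^{C_0},
\end{equation}
where $C_0=C_0(d)$ is a sufficiently large constant.

\begin{theorem}[Asymptotics of the nullity]\label{t:nullity}
Assume \eqref{e:polylog}. There are events $\mathcal E_n$ with $\PP[\mathcal E_n]\to1$ such that
\[
\E[(D_n-N_n)\one_{\mathcal E_n}]=O(\mu_n\la^{-1/4}).
\]
If also $\mu_n\to\infty$, then $D_n/\mu_n\to1$ in probability.
\end{theorem}

\subsection{Results on the support of solutions}

Put
\begin{equation}\label{e:delta}
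\ell:=(\log n)^2,\qquad \delta:=\ell^{26}/\la .
\end{equation}
We call $v$ \emph{clustered} if every ball of radius $10$ contains at most $\ell^6$ points of $\supp v$, and $\supp v$ can be partitioned into \emph{clusters} of diameter at most $\delta$, on each of which $v$ has sum zero.

\begin{theorem}[Dichotomy for supports]\label{t:dich}
Assume \eqref{e:polylog}. There is a sequence $\gamma_n\to0$ such that, with high probability, every almost null vector of $\X_n$ is either clustered or \emph{dense}. Here dense means that the vector vanishes at no more than $\gamma_n\la$ sample points in each ball of radius $1$.
\end{theorem}

\begin{remark}
The passage from small to large supports in the proof of Theorem \ref{t:dich} uses compactness. We therefore obtain no rate of convergence in Theorem \ref{t:main}. We also do not treat domains with boundary.
\end{remark}

\subsection{Overview of proofs}\label{ss:overview}

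We compare $D_n$ with the number of smallest obstructions, and use a separate argument for each range of sizes of the remaining null vectors. Penrose and Yang \cite{PY} use a scheme of this kind to compare the number of components with the number of isolated vertices.

Section \ref{s:prelim} contains preliminary lemmas. In Section \ref{s:obs} we compute the factorial moments of $N_n$. The two points of a pair are typically at distance of order $1/\la$, which is also the scale of finite clusters in high-density continuum percolation \cite{Ale}.

Section \ref{s:large} treats vectors whose support has positive density somewhere. We show, simultaneously for all $v$, that $u_v$ is rarely zero in any region crossed by many of the spheres $S(x)$, $x\in\supp v$. The proof combines the Fourier approach to Littlewood--Offord inequalities (see Hal\'asz \cite{Hal}) with a martingale whose variance is small because spherical averaging is a smoothing operation. We deduce that the kernel has small rank in each bounded region. This allows us to transfer information from the set $Z(v)$ to the sample points, and then \eqref{e:uv} forces the support to spread over the whole torus.

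In Section \ref{s:small} we show that all other almost null vectors are clustered, and we classify the clustered null vectors. In Section \ref{s:dense} we exclude dense null vectors, using vertices that have many other points almost exactly at distance $1$. Small displacements of those points switch single edges independently, so the quadratic Littlewood--Offord inequality of \cite{CTV} becomes available.

\section{Preliminaries}\label{s:prelim}

A \emph{window} is a closed axis-parallel cube $Q$ of side $3$. Let $Q^-$ and $Q^+$ be the concentric cubes of sides $1$ and $9$. We identify these cubes with subsets of $\R^d$. A \emph{figure} is a finite, possibly empty, union of closed dyadic subcubes of $Q$. For a figure $F$ and $\beta\ge0$ put
\[
\Sigma_\beta(F):=\{x:\ \big||x-y|-1\big|\le\beta\text{ for some }y\in F\}.
\]

\subsection{Geometrical and analytic tools}

\begin{lemma}\label{l:sphere}
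Let $\omega$ be uniform on $S(o)$, let $0<h\le1$, and let $|z|=\rho>0$. Then
\[
\PP\big[\,\big||\omega-z|-1\big|\le h\big]\le\frac{Ch}{b_h(\rho)},\qquad
\text{where } b_h(\rho):=\min\big(\rho,\,(|\rho-2|+h)^{1/2}\big).
\]
The probability is zero if $\rho>3$.
\end{lemma}

\begin{proof}
The event implies $|\omega\cdot z/\rho-\rho/2|\le3h/(2\rho)$. Since $d\ge2$, the variable $\omega\cdot z/\rho$ has density at most $C(1-t^2)^{-1/2}$ on $[-1,1]$. Integrating over the interval gives $Ch/\rho$ if $\rho\le1$, and $Ch(|\rho-2|+h)^{-1/2}$ if $1<\rho\le3$.
\end{proof}

\begin{lemma}\label{l:cross}
Suppose that \eqref{e:cross} holds and that $|x_i-y_i|\le t\le1/4$ for $i=1,2$. Then
\[
\big||x_2-x_1|-1\big|\le Ct^2,\qquad |(y_i-x_i)\cdot(x_2-x_1)|\le Ct^2\quad(i=1,2).
\]
\end{lemma}

\begin{proof}
Put $g(x,y):=|x-y|^2-1$. Then
\[
g(x_1,y_2)+g(y_1,x_2)-g(x_1,x_2)-g(y_1,y_2)=2(y_1-x_1)\cdot(y_2-x_2).
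\]
By \eqref{e:cross}, each of the four summands on the left is non-negative. So each is at most $2t^2$. The claims follow by considering $g(x_1,x_2)$ and its differences from $g(y_1,x_2)$ and $g(x_1,y_2)$.
\end{proof}

Fix a unit vector $\be$. Let $\sigma^\pm$ be the measures on $S(o)$ with densities $(\pm\omega\cdot\be)_+$ with respect to surface measure, and let $\sigma:=\sigma^++\sigma^-$. For $t>0$ define the lunes
\[
\Lambda_t^+:=B(t\be,1)\setminus B(o,1),\qquad \Lambda_t^-:=B(o,1)\setminus B(t\be,1).
\]

\begin{lemma}\label{l:fourier}
(i) The Fourier transforms of $\sigma^\pm$ vanish at infinity. As $t\downarrow0$, the Fourier transforms of $t^{-1}\one_{\Lambda_t^\pm}$ converge uniformly to those of $\sigma^\pm$.

(ii) There is a function $\psi$ with $\psi(\tau)\to0$ as $\tau\downarrow0$ and the following property. Partition $\R^d$ into a grid of cubes $q$ of side $\tau$. If $t$ is small enough in terms of $\tau$, then for every $\Phi\in L^2(\R^d)$ the function $g:=\Phi*\one_{\Lambda_t^\pm}$ satisfies
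\[
\sum_q\int_q|g-g_q|^2\le t^2\psi(\tau)\|\Phi\|_2^2,
\]
where $g_q$ is the mean of $g$ over $q$.
\end{lemma}

\begin{proof}
(i) For $d\ge2$ the Fourier transform of surface measure vanishes at infinity. The same then holds for $\sigma^\pm$, by uniform approximation of their densities by trigonometric polynomials. The average of the translates of $\sigma^\pm$ by $t'\be$, $0\le t'\le t$, is $t^{-1}$ times the indicator of the set swept out by a hemisphere. That set differs from $\Lambda_t^\pm$ by volume $o(t)$. Averaging the translates multiplies the transform by a bounded factor tending to $1$ locally uniformly. This proves (i).

(ii) The sum is at most $2^d\sup_{|z|\le\sqrt d\tau}\|g-g(\cdot+z)\|_2^2$. Now use Plancherel's identity and (i).
\end{proof}

The next lemma says that a window splits, up to small errors, into a part crossed by many spheres and a part crossed by almost none.

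\begin{lemma}\label{l:family}
For every $\eps>0$ there are $\beta>0$ and a finite family $\cF_\eps$ of figures with the following property. For each measurable $h:Q^+\to[0,2]$, extended by zero, some $F\in\cF_\eps$ satisfies
\begin{equation}\label{e:family}
\int_{\Sigma_\beta(F)}h<\eps,\qquad
|\{y\in Q\setminus F:\ h*\sigma(y)\le\beta\}|<\eps/2 .
\end{equation}
\end{lemma}

\begin{proof}
First fix $h$. Put $E_1:=Q\cap\{h*\sigma=0\}$ and $E_2:=\{h>0\}$. Choose compact sets $K_i\subset E_i$, consisting of Lebesgue density points of $E_i$, with $|E_i\setminus K_i|<\eps/4$.

We claim that no $y\in K_1$ and $x\in K_2$ are at distance $1$. This is Steinhaus's argument. If they were, then $|(E_1+\omega)\cap E_2|$ would be positive for $\omega=x-y$, and hence for all nearby $\omega$. Since $\sigma$ charges every open subset of the sphere, we would get $\int_{E_1}h*\sigma>0$, which is false.

By compactness there are therefore a figure $F\supset K_1$ and $\beta>0$ with $\Sigma_\beta(F)\cap K_2=\varnothing$. After decreasing $\beta$ we obtain \eqref{e:family}.

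The admissible functions $h$ form a weakly compact subset of $L^2(Q^+)$. By Lemma \ref{l:fourier}(i), the map $h\mapsto h*\sigma$ is continuous from this set to $L^2(\R^d)$ with the norm topology. So for fixed $(F,\beta)$, condition \eqref{e:family} is open in $h$. Take a finite subcover, and let $\beta$ be the least of the finitely many values.
\end{proof}

\subsection{Probabilistic tools}

\begin{lemma}[Littlewood--Offord inequalities]\label{l:LO}
Let $\xi_1,\dots,\xi_s$ be independent Bernoulli variables with parameters in $[1/4,3/4]$. Let $p$ be either an affine function in which every $\xi_i$ has a non-zero coefficient, or a quadratic polynomial in which every $\xi_i\xi_j$, $i\ne j$, has a non-zero coefficient. Then $\PP[p(\xi)=0]\le Cs^{-1/8}$.
\end{lemma}

\begin{proof}
For parameter $1/2$ these are the inequality of Erd\H os and the quadratic inequality of Costello, Tao and Vu; both are in \cite[Section 4]{CTV}. (Linear terms can be absorbed into the quadratic form, as $\xi_i^2=\xi_i$.) In general each $\xi_i$ is an equal mixture of a fair bit and another bit. Outside an event of probability $e^{-cs}$, at least $s/4$ of the variables use the fair bit. Condition on which ones do, and on the values of the others.
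\end{proof}

We also use a standard martingale bound. Suppose that real martingale differences satisfy $|\Delta_k|\le b$, and that their conditional variances sum to at most a constant $V$. The inequality $e^x\le1+x+x^2e^{|x|}$ gives
\begin{equation}\label{e:mart}
\PP\Big[\Big|\sum_k\Delta_k\Big|\ge\eta\Big]\le2\exp\big(-\alpha\eta+\alpha^2e^{\alpha b}V\big),\qquad\alpha,\eta>0 .
\end{equation}

\begin{lemma}[Regularity of the sample]\label{l:reg}
Assume \eqref{e:polylog}. With high probability the following hold.
\begin{itemize}
\item[(R1)] Every ball of radius $10$ contains at most $C\la$ sample points.
\item[(R2)] Let $x\in\X_n$ and $0<t\le1$. At most $C(\la t^2+\ell)$ sample points lie in $B(x,t)$. For $\rho\in\{1,2\}$, at most $C(\la t+\ell)$ sample points have distance from $x$ in $[\rho-t,\rho+t]$.
\item[(R3)] Let $1/\la\le t\le\la^{-1/2}$. In every ball of radius $10$, at most $C\ell(\la^2t^2+\ell)$ sample points have another sample point within distance $t$.
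\end{itemize}
\end{lemma}

\begin{proof}
It suffices to consider $O(n)$ centres and $O(\log n)$ dyadic values of $t$. Then (R1) and (R2) follow from Chernoff bounds. The probability that a given ball of radius $12$ contains $k$ disjoint two-point sets of diameter at most $t$ is at most $(C\la^2t^2)^k/k!$. This is at most $e^{-\ell}$ when $k\ge C'(\la^2t^2+\ell)$. Every point counted in (R3) is within $t$ of a point in a maximal family of such sets. So (R3) follows from (R2).
\end{proof}

\section{The number of obstructions}\label{s:obs}

Write $(N)_k:=N(N-1)\cdots(N-k+1)$.

\begin{proposition}\label{p:moments}
Suppose that $\la\to\infty$. Then $\E[N_n]\sim\mu_n$. If also $\liminf\mu_n>0$, then $\E[(N_n)_k]\sim\mu_n^k$ for each fixed $k$.
\end{proposition}

\begin{proof}
We first count all obstructions. Consider a motif with $m\in\{2,3\}$ pairs and vector $v$. Each pair contributes two lunes to $W(v)$. Different pairs are at distance $1+o(1)$, so by Lemma \ref{l:sphere} the overlaps of their lunes are of smaller order. Hence, uniformly over motifs,
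\begin{equation}\label{e:void}
|W(v)|=(2\theta_{d-1}+o(1))\sum_{i=1}^m|x_i-y_i| .
\end{equation}
The motif has exactly $2m$ labellings, since the choice of $x_1$ determines the rest. So the expected number of obstructions with $m$ pairs is
\begin{equation}\label{e:mean}
\frac{(1+o(1))\la^{2m}}{2m}\int\Big(1-\frac{\la|W(v)|}{n}\Big)^{n-2m}dx\,dy,
\end{equation}
where the integral is over labelled motifs in $\T$. The integral over $x_1$ gives a factor $L^d=n/\la$.

\emph{The case $m=2$.} Write
\[
x_2=x_1+(1+s/\la^2)f,\qquad y_i=x_i+h_i/\la+g_if/\la^2,
\]
where $f$ is a unit vector and $h_i\perp f$. The Jacobian is $(1+o(1))\la^{-2d-4}$. For the four couples in \eqref{e:cross}, the quantities $\la^2(\text{distance}^2-1)$ tend respectively to
\[
2s,\quad 2s-2g_1+2g_2+|h_1-h_2|^2,\quad 2s+2g_2+|h_2|^2,\quad 2s-2g_1+|h_1|^2 .
\]
The first two must be negative and the last two positive. Their absolute values then sum to $2h_1\cdot h_2$. Thus $(s,g_1,g_2)$ ranges over a simplex of volume $(h_1\cdot h_2)_+^3/6$.

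To justify the limit, put $R:=\la\max_i|x_i-y_i|\le\la^{1/4}$. Lemma \ref{l:cross} gives $|s|,|g_i|\le CR^2$, and it follows that $R\le2(|h_1|+|h_2|)$. So \eqref{e:void} provides an integrable majorant, and \eqref{e:mean} is asymptotic to $c_d'n\la^{-2d-1}$.

\emph{The case $m=3$.} Write $x_{i+1}-x_i=(1+s_i/\la)f_i$ with $|f_i|=1$, and $y_i=x_i+h_i/\la$. Integrate out the rotations of the triangle $x_1x_2x_3$. The point $x_3$ lies on a $(d-2)$-sphere of radius $\sqrt3/2+o(1)$, and the angle at $x_3$ has sine $\sqrt3/2+o(1)$. So $dx_2\,dx_3$ becomes
\[
(1+o(1))\,d(d-1)\theta_d\theta_{d-1}(\sqrt3/2)^{d-3}\la^{-3}\,ds_1\,ds_2\,ds_3 .
\]
Put $\alpha:=f_i\cdot h_i$ and $\beta:=f_i\cdot h_{i+1}$. Between the $i$th and $(i+1)$th pairs, the quantities $\la(\text{distance}-1)$ tend to $s_i-\alpha$ for $y_ix_{i+1}$, and to $s_i$, $s_i+\beta$, $s_i-\alpha+\beta$ for the other three couples. The condition in Definition \ref{d:motif} therefore confines $s_i$ to an interval of length $\min(\chi_i\alpha,\chi_i\beta)_+$. We always have $|s_i|\le|h_i|+|h_{i+1}|$, so dominated convergence applies again, and \eqref{e:mean} is asymptotic to $c_d''n\la^{2-3d}$.

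The sum of the two expectations is asymptotic to $\mu_n$.

\emph{Several obstructions.} If $\liminf\mu_n>0$, then $L\to\infty$. Apply the same substitutions to ordered $k$-tuples of disjoint obstructions. For all but a fraction $o(1)$ of the positions of their first points, the motifs are at mutual distance more than $10$, so the sets $W(v)$ are disjoint. For all positions, the volume of the union of these sets is at least their average volume, which provides a majorant. So the expected number of such $k$-tuples is asymptotic to $\mu_n^k$.

\emph{Overlaps.} Condition on one obstruction, or on $k$ obstructions at mutual distance more than $10$. The other points are independent, with density at most $2L^{-d}$. No motif contains another motif. So if a further obstruction meets one of the given ones, say $O$, then one of two events occurs. Either a new point lies within $\la^{-3/4}$ of $O$, or a pair of new points lies at distance $1+O(\la^{-3/4})$ from a point of $O$. These events have probabilities $O(\la^{1-3d/4})$ and $O(\la^{5/4-3d/4})$, both $o(1)$. Hence the restriction to obstructions counted by $N_n$ does not change the asymptotics.
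\end{proof}

\section{Vectors with large support}\label{s:large}

We assume \eqref{e:polylog} from here until the proof of Theorem \ref{t:main}.

\subsection{A uniform estimate for zero sets}

We say that a finite set $\X\subset\T$ has \emph{property $\mathcal Z(Q,\eps)$} if for every $v\in\R^\X$ there is $F\in\cF_\eps$ with
\begin{equation}\label{e:Z}
|(Z(v)\cap Q)\setminus F|\le\eps,\qquad \#(\supp v\cap\Sigma_0(F))\le\eps\la .
\end{equation}
This property passes from $\X$ to its subsets.

\begin{proposition}\label{p:Z}
For each $\eps>0$ there is $c(\eps)>0$ such that, for large $n$ and any given window $Q$, the set $\X_n$ has property $\mathcal Z(Q,\eps)$ with probability at least $1-e^{-c(\eps)\la}$.
\end{proposition}

\begin{proof}
Take $\beta$ from Lemma \ref{l:family}. Divide $Q^+$ into cubes $q$ of side $\tau$, where $\tau<\beta/\sqrt d$ is a small constant to be chosen. With probability $1-e^{-c(\tau)\la}$, each cube contains at most $2\la\tau^d$ points. Condition on the indices of the points in each cube, and assume that this bound holds. The points in $Q^+$ are then independent and uniform in their cubes. Probabilities and expectations below are conditional ones.

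For a set $H$ of indices of points in $Q^+$, let $h_H$ be the function equal to $\#\{j\in H:X_j\in q\}/(\la\tau^d)$ on each cube $q$. Put
\[
T_H:=\{y\in Q:h_H*\sigma(y)>\beta\}.
\]
Under the conditioning, these objects are not random. For a vector $v$, let $H(v)$ be the set of indices of the points of $\supp v\cap Q^+$.

\medskip\noindent\textbf{Claim.} \emph{Let $\eta>0$. If $s$ is a sufficiently large constant, $\tau$ is sufficiently small in terms of $s$ and $\eta$, and $t:=s/\la$, then with probability at least $1-e^{-\la}$,}
\begin{equation}\label{e:claim}
|\{y\in T_{H(v)}:u_v(y+t\be)=u_v(y)\}|\le\eta\quad\text{\emph{for all} }v .
\end{equation}

\emph{Step 1: concentration.} Given phases $\phi=(\phi_j)$, define
\[
\kappa_j(y):=\sum_\pm(e^{\pm i\phi_j}-1)\one_{\Lambda_t^\pm}(X_j-y),\qquad
J(H,\phi):=\int_{T_H}\prod_j(1+\kappa_j(y))\,dy .
\]
Reveal the points in at most $2\la\tau^d$ rounds, taking at most one point from each cube in each round, and number them in this order. The differences of the Doob martingale of $J(H,\phi)$ are
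\[
\Delta_k=\int\Phi_k\,(\kappa_k-\E\kappa_k),\qquad
\Phi_k:=\one_{T_H}\prod_{j<k}(1+\kappa_j)\prod_{j>k}(1+\E\kappa_j).
\]
We have $|\Phi_k|\le\one_Q$, $|\Delta_k|\le Ct$ and $\|\Phi_{k+1}-\Phi_k\|_1\le Ct$. Moreover
\[
\int\Phi_k\kappa_k=\sum_\pm(e^{\pm i\phi_k}-1)\,(\Phi_k*\one_{\Lambda_t^\pm})(X_k).
\]
A round has at most $(9/\tau)^d$ steps. So within a round, all the $\Phi_k$ are at $L^2$-distance $o(1)$ from the first of them. Apply Lemma \ref{l:fourier}(ii) to that first function. It shows that the conditional variances in the round sum to at most $C\tau^{-d}t^2(\psi(\tau)+o(1))$. Over all rounds, the sum is at most
\[
V:=Cs^2(\psi(\tau)+o(1))/\la ,
\]
where the $o(1)$ term is deterministic and uniform in $H$ and $\phi$.

The function $J(H,\cdot)$ is $Cs$-Lipschitz in the supremum norm. So, up to an error $\eta/8$, it suffices to consider $e^{K\la}$ choices of $(H,\phi)$, where $K$ depends on $s$ and $\eta$ but \emph{not on} $\tau$. Apply \eqref{e:mart} to the real and imaginary parts, with deviation $\eta/8$ and $\alpha:=8(K+3)\la/\eta$. We can choose $\tau$ so small that $\alpha^2e^{C\alpha t}V\le\la$ for large $n$. Then, with probability at least $1-e^{-\la}$,
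\begin{equation}\label{e:conc}
|J(H,\phi)-\E J(H,\phi)|\le\eta/2\quad\text{for all }H,\phi .
\end{equation}

\emph{Step 2: the mean.} Put $p_j(y):=\PP[X_j-y\in\Lambda_t^+\cup\Lambda_t^-]\le C\tau^{-d}t$ and $m_H:=\sum_{j\in H}p_j$. By Lemma \ref{l:fourier}(i), $\|m_H-s\,h_H*\sigma\|_2=o(1)$ uniformly in $H$. Use the bound $|1+z|\le\exp(\operatorname{Re}z+|z|^2/2)$ and then Jensen's inequality. Wherever $m_H>0$, this gives
\[
\prod_j|1+\E\kappa_j|\le2\exp\Big(-\sum_{j\in H}p_j(1-\cos\phi_j)\Big)
\le2\sum_{j\in H}\frac{p_j}{m_H}\,e^{-m_H(1-\cos\phi_j)} .
\]

Now take any $v$, and put $H=H(v)$ and $\phi_j=\vartheta v_{X_j}$. Then
\[
\prod_j(1+\kappa_j(y))=\exp\big(i\vartheta\,(u_v(y+t\be)-u_v(y))\big).
\]
Average over $\vartheta\in[0,\Theta]$ and let $\Theta\to\infty$. The average of $J(H,\phi)$ tends to the left side of \eqref{e:claim}. For $j\in H$ we have $v_{X_j}\neq0$, so the average of $e^{-m_H(1-\cos\phi_j)}$ has limit at most $\min(1,Cm_H^{-1/2})$. By \eqref{e:conc}, the left side of \eqref{e:claim} is at most
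\[
\frac\eta2+2\int_{T_H}\min(1,Cm_H^{-1/2})\le\frac\eta2+C(s\beta)^{-1/2}+o(1).
\]
This proves the Claim.

\emph{Step 3: conclusion.} Let $I:=\lceil2(4^d+1)/\eps\rceil$ and $\eta:=I^{-2}$. Apply the Claim with $s,2s,\dots,Is$ and a common $\tau$. Put $E:=Z(v)\cap T_{H(v)}$. The translates $E+kt\be$, $1\le k\le I$, lie in a cube of volume $4^d$, and any two of them meet in volume at most $\eta$. Hence $I|E|\le4^d+I^2\eta$, so $|E|\le\eps/2$.

Let $F$ be the figure given by Lemma \ref{l:family} for $h_{H(v)}$. Then the first part of \eqref{e:Z} holds. The second part holds because every cube $q$ that meets $\Sigma_0(F)$ is contained in $\Sigma_\beta(F)$.
\end{proof}

\subsection{The local rank of the kernel}

Let $\rk(\X,Q)$ be the dimension of the space of restrictions to $\X\cap Q$ of the null vectors of $\X$.

\begin{lemma}\label{l:rank}
Given $\gamma,K>0$, there is $\eps>0$ such that for large $n$ and all $n'\le n$, the set $\X:=\{X_1,\dots,X_{n'}\}$ satisfies
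\[
\PP[\X\text{ has property }\mathcal Z(Q,\eps)\text{ and }\rk(\X,Q)\ge\gamma\la]\le e^{-K\la}.
\]
\end{lemma}

\begin{proof}
Suppose the event occurs. Put $\cK:=\ker A(\X)$, $m:=\lceil\gamma\la\rceil$ and $t:=\lfloor m/20\rfloor$. Choose a set $P\subset\X\cap Q$ of $m$ points whose coordinates are linearly independent functionals on $\cK$.

Let $Y$ be an ordered $t$-tuple of distinct points of $P$. Extending vectors by zero, we have
\begin{equation}\label{e:KY}
\ker A(\X\setminus Y)=\cK_Y:=\{v\in\cK:v|_Y=0\}.
\end{equation}
Indeed, if $w\in\ker A(\X\setminus Y)$, then $A(\X)w$ is supported on $Y$, and by symmetry it is orthogonal to $\cK$. As $\cK$ restricts onto $\R^Y$, we get $A(\X)w=0$. The other inclusion is clear.

By a fixed measurable rule depending only on $\X\setminus Y$, choose a null vector $w$ of $\X\setminus Y$ whose support contains the supports of all the others. By such a rule also choose $F_Y\in\cF_\eps$ satisfying \eqref{e:Z} for $w$. Put $E_Y:=(Z(w)\cap Q)\setminus F_Y$. (For a general tuple $Y$ make the same definition, with $E_Y:=\varnothing$ if no such figure exists.) Then $|E_Y|\le\eps$. By \eqref{e:uv} and \eqref{e:KY},
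\[
Y\subset Z(w)\cap Q\subset F_Y\cup E_Y .
\]

For $v\in\cK_Y$, the function $u_v$ on $F_Y$ is linearly determined by the coordinates of $v$ in $\supp w\cap\Sigma_0(F_Y)$ together with one value on each cube of $F_Y$. Also $v_x=u_v(x)$ for all $x\in\X$. So the coordinates in $\X\cap F_Y$ have rank at most $\eps\la+C(\eps)$ on $\cK_Y$. Their rank on $\cK$ is larger by at most $t$. If $\eps$ is small, it follows that $\#(P\cap F_Y)\le2t$.

There are at least $(0.95m)^t$ tuples $Y$. The number that have at least $t/2$ entries in some $F\in\cF_\eps$ with $\#(P\cap F)\le2t$ is at most
\[
\#\cF_\eps\cdot2^t(2t)^{t/2}m^{t/2}\le\#\cF_\eps\cdot(0.64m)^t .
\]
So at least $(\gamma\la/2)^t$ tuples $Y$ in $\X\cap Q$ have at least $t/2$ entries in $E_Y$. Since $E_Y$ depends only on $\X\setminus Y$, the expected number of such tuples is at most $(2\la\sqrt{3^d\eps})^t$. By Markov's inequality, the probability in the statement is at most $(4\sqrt{3^d\eps}/\gamma)^t$. This is at most $e^{-K\la}$ when $\eps$ is small.
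\end{proof}

\begin{lemma}\label{l:transfer}
For each $\gamma>0$ there are $\eps\in(0,\gamma)$ and $c(\gamma)>0$ with the following property. Fix a figure $E\subset Q$. For large $n$, with probability at least $1-ne^{-c(\gamma)\la}$, every almost null vector $v$ of $\X_n$ with $|Z(v)\cap E|\le\eps$ vanishes at fewer than $\gamma\la$ sample points in $E$.
\end{lemma}

\begin{proof}
Split $Q^+$ into $3^d$ windows $Q_i$. Put $t:=\lfloor\gamma\la/3\rfloor$ and $\gamma':=\gamma/(10\cdot3^d)$. Let $K$ be large, and take $\eps'$ from Lemma \ref{l:rank} for $(\gamma',K)$. By Proposition \ref{p:Z} we may assume that $\X_n$, and hence each of its subsets, has all the properties $\mathcal Z(Q_i,\eps')$.

Suppose that $v$ violates the conclusion, and that $A_nv$ is supported on $\{z\}$. There are at least $(\gamma\la/2)^t$ ordered tuples $Y=(y_1,\dots,y_t)$ of distinct sample points in $E\setminus\{z\}$ at which $v$ vanishes. For each of them, $u_v$ vanishes on $Y$, and $v$ belongs to the space
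\[
V:=\{w\in\R^{\X_n\setminus Y}:\ \supp(A(\X_n\setminus Y)w)\subset\{z\}\}.
\]
The kernel of $A(\X_n\setminus Y)$ has codimension at most $1$ in $V$. We count these tuples in two cases.

Suppose first that $\rk(\X_n\setminus Y,Q_i)\ge\gamma'\la$ for some $i$. By Lemma \ref{l:rank}, the expected number of such tuples in $Q$ is at most $3^d(3^d\la)^te^{-K\la}$.

Otherwise the space $U_0:=\{u_w|_Q:w\in V\}$ has dimension at most $\gamma\la/10+1\le t/2$. Let $U_k$ consist of the members of $U_0$ that vanish at $y_1,\dots,y_k$. Let $E_k$ be the set of common zeros of $U_{k-1}$ in $E$. Since $u_v|_Q\in U_{k-1}$, we have $|E_k|\le\eps$. The dimension drops at most $t/2$ times, so $y_k\in E_k$ for at least $t/2$ values of $k$. The set $E_k$ is determined by $\X_n\setminus Y$, $z$ and $y_1,\dots,y_{k-1}$. So the expected number of such $(z,Y)$ is at most $n(2\la\sqrt{3^d\eps})^t$.

Divide both bounds by $(\gamma\la/2)^t$ and apply Markov's inequality, taking $K$ large and $\eps$ small.
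\end{proof}

\subsection{Spreading of the support}

\begin{proposition}\label{p:spread}
There is a sequence $\gamma_n\to0$ such that, with high probability, every almost null vector of $\X_n$ either has at most $\gamma_n\la$ non-zero coordinates in each unit ball, or has at most $\gamma_n\la$ zero coordinates in each unit ball.
\end{proposition}

\begin{proof}
For a window $Q$, consider the following countable list of conditions, where $k\ge1$.
\begin{itemize}
\item For a dyadic subcube $q$ of $Q^+$, the number $\#(\X_n\cap q)$ is within $\la/k$ of $\la|q|$.
\item The set $\X_n$ has property $\mathcal Z(Q,1/k)$.
\item For a figure $E$, the conclusion of Lemma \ref{l:transfer} holds with $\gamma=1/k$.
\end{itemize}
Each condition fails with probability $o(1/n)$. Take the $O(n)$ windows centred on a grid in $\T$ with spacing in $[1/4,1/2]$. There is a sequence $j_n\to\infty$ such that, with high probability, all these windows satisfy the first $j_n$ conditions. Call such a sample \emph{good}.

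Take any deterministic sequence of good samples with $n\to\infty$, together with grid windows and almost null vectors $v_n$. Translate the windows to a fixed window $Q$. Along a subsequence, $\la^{-1}$ times the counting measure of $\supp v_n\cap Q^+$ converges weakly to a measure with a density $h:Q^+\to[0,1]$. We may also assume that $\one_{Z(v_n)}$ converges weakly in $L^2(Q)$ to some $\zeta:Q\to[0,1]$.

Let $\eps=1/k$. Along a further subsequence the figure $F$ in \eqref{e:Z} is constant. Then $\int_{Q\setminus F}\zeta\le\eps$, and $h$ has integral at most $\eps$ over the interior of $\Sigma_0(F)$. For each unit vector $\omega$ this gives $\int_Q\zeta(y)h(y+\omega)\,dy\le2\eps$. As $k$ is arbitrary,
\begin{equation}\label{e:lim1}
\zeta(y)\,h(y+\omega)=0\quad\text{for almost every }y\in Q .
\end{equation}

Next let $\gamma=1/k$ and take $\eps$ from Lemma \ref{l:transfer}. Choose a figure $E$ that differs from $\{\zeta=0\}$ by volume less than $\eps/2$. Then $|Z(v_n)\cap E|\le\eps$ for large $n$, so $\int_E(1-h)\le\gamma$. Hence
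\begin{equation}\label{e:lim2}
h=1\quad\text{almost everywhere on }\{\zeta=0\}.
\end{equation}

By \eqref{e:lim1} and \eqref{e:lim2}, for each unit vector $\omega$ and almost every $x$ with $x+\omega\in Q$, the inequality $h(x)>0$ implies $h(x+\omega)=1$. Every vector of length at most $2$ is a sum of two unit vectors. So for almost all $x,x'\in Q^-$ with $|x-x'|\le2$, the inequality $h(x)>0$ implies $h(x')=1$. Therefore $h=0$ almost everywhere on $Q^-$, or $h=1$ almost everywhere on $Q^-$.

We have shown the following, uniformly over good samples, almost null vectors and grid windows: the cube $Q^-$ contains either $o(\la)$ non-zero coordinates or $o(\la)$ zero coordinates. For neighbouring grid windows, the cubes $Q^-$ share at least $\la/4$ sample points. So the same alternative holds in every window. Each unit ball is covered by a bounded number of these cubes, and the result follows.
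\end{proof}

\section{Vectors with small support}\label{s:small}

\subsection{Reduction to clusters}

The next lemma uses the sample compression argument of learning theory; see \cite{FW}.

\begin{lemma}\label{l:VC}
With high probability the following holds for all almost null vectors $v$, all $x\in\T$ and all $1\le k\le\la/2$. If $\#(\supp v\cap B(x,6))\le k$, then
\[
|W(v)\cap B(x,3)|\le C\big(k\log(\la/k)+\ell\big)/\la .
\]
\end{lemma}

\begin{proof}
Take $z$ with $|x-z|\le1$ from a fixed set of $O(n)$ points. Let $P$ be the set of points of $\supp v\cup\supp A_nv$ in $B(z,5)$, so that $\#P\le k+1$. Let $V$ be the space of those $w\in\R^P$ for which $u_w$ vanishes at all sample points in $B(z,4)\setminus P$. By \eqref{e:uv}, $v|_P\in V$.

The space $V$ is already determined by the equations at a set $P'$ of at most $k+1$ of these sample points. So the set
\[
W(P,P'):=B(z,4)\cap\bigcup_{w\in V}W(w)
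\]
depends only on the locations of the points of $P$ and $P'$. It contains $W(v)\cap B(z,4)$, and it contains no sample point outside $P$. The expected number of $(P,P')$ for which this set contains no other sample point and has volume at least $b$ is at most $(C\la/k)^{2k+2}e^{-\la b/2}$. A union bound over $z$ and $k$ completes the proof.
\end{proof}

\begin{proposition}\label{p:cluster}
There is $\gamma_0>0$ such that, with high probability, every almost null vector with at most $\gamma_0\la$ non-zero coordinates in each unit ball is clustered.
\end{proposition}

\begin{proof}
Assume the conclusions of Lemmas \ref{l:reg} and \ref{l:VC}. Let $v\ne0$ be such a vector, and let $H$ be its support.

\emph{Step 1: the support is locally small.} Let $k\le\gamma_0\la$ be the largest number of points of $H$ in a unit ball, attained in $B(x_0,1)$. Put $h:=K\la^{-1}\log(\la/k)$, where $K$ is a large constant. Call $x\in H\cap B(x_0,1)$ \emph{solitary} if no other sample point lies within $\ell^2/\la$ of it. By (R3), at most $C\ell^5$ points of $H\cap B(x_0,1)$ are not solitary.

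Let $x$ be solitary. There are at most $Ck$ other points $x'\in H\cap B(x,3)$, and each has $b_{2h}(|x-x'|)\ge\ell^2/\la$. By (R2), at most $C(\la t^2+\ell)$ of them have $b_{2h}(|x-x'|)\le t$, for $t\le 1$. Ordering them by this quantity, we get
\[
\sum_{x'}b_{2h}(|x-x'|)^{-1}\le C\la/\ell+C\sqrt{k\la}.
\]
Call a direction $\omega$ \emph{free} if $x+\omega$ is at distance more than $2h$ from every sphere $S(x')$, $x'\in H\setminus\{x\}$. By Lemma \ref{l:sphere}, the proportion of directions that are not free is at most
\[
CK\log(\la/k)\big(1/\ell+\sqrt{k/\la}\big).
\]
This is at most $1/2$ if $\gamma_0$ is small in terms of $K$ and $n$ is large.

For free $\omega$, the function $u_v$ is constant on each half of the segment $x+[1-h,1+h]\omega$, and the two constants differ by $v_x\ne0$. So one half lies in $W(v)$. Free segments belonging to different points $x$ are disjoint. If at least half of the $k$ points are solitary, we obtain
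\[
|W(v)\cap B(x_0,3)|\ge ckh=cK\la^{-1}k\log(\la/k).
\]
For large $K$ this contradicts Lemma \ref{l:VC} unless $k\le\ell$. In all cases, therefore, $k\le C\ell^5$. So each ball of radius $10$ contains at most $\ell^6$ points of $H$. Lemma \ref{l:VC} now gives
\begin{equation}\label{e:Wsmall}
|W(v)\cap B(x,3)|\le\ell^7/\la\quad\text{for all }x\in\T .
\end{equation}

\emph{Step 2: the sums vanish.} Join two points of $H$ if their distance is at most $\ell^{20}/\la$, and take the components as clusters. They have diameter at most $\delta$. Fix a cluster $P$ and a point $x\in P$. For a uniform direction $\omega$, put $g(t):=u_v(x+t\omega)$ for $1/2\le t\le3/2$. By \eqref{e:Wsmall}, with probability at least $1/2$ the set $\{g\ne0\}$ has length less than $w:=C\ell^7/\la$.

For $p\in P$, the ray leaves $B(p,1)$ at a time $t_p\in[1-\delta,1+\delta]$. The exit point has bounded density on $S(p)$. By Lemma \ref{l:sphere}, the probability that some exit point is within $w$ of a sphere $S(x')$ with $x'\in H\setminus P$ is at most
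\[
C\ell^{12}\big(w\la/\ell^{20}+\sqrt w\big)=o(1).
\]
Choose $\omega$ for which this does not happen and $\{g\ne0\}$ has length less than $w$.

Let $J$ be a component of $\bigcup_{p\in P}[t_p-w,t_p+w]$. On $J$, the function $g$ changes only at the times $t_p$. It is therefore constant on an interval of length $w$ at each end of $J$, and so it vanishes on both. Hence $\sum_{p:\,t_p\in J}v_p=0$. Summing over $J$ gives $\sum_{p\in P}v_p=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:dich}]
Combine Propositions \ref{p:spread} and \ref{p:cluster}.
\end{proof}

\subsection{Classification of clustered null vectors}

By \eqref{e:polylog} we may assume $\delta\le\la^{-3/4}$. A \emph{group} is a set of at least two sample points with diameter at most $\delta$. We use three relations between disjoint groups.
\begin{itemize}
\item They are \emph{linked} if there is both an edge and a non-edge between them.
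\item They are \emph{tied} if all distances between them lie in $[1-2\delta,1+2\delta]$. Linked groups are tied.
\item Their link is \emph{crossed} if \eqref{e:cross} holds for some $x_1,y_1$ in one group and $x_2,y_2$ in the other.
\end{itemize}
A \emph{configuration} is a family of disjoint groups that is connected by ties. Its \emph{excess} is the sum of $\#P-1$ over its groups $P$. It is \emph{basic} if it consists of two groups of size two with a crossed link, or of three mutually tied groups of size two. Let $B_n$ be the total number of objects of the following kinds:
\begin{itemize}
\item[(B1)] a configuration of excess $5$;
\item[(B2)] a configuration of excess $3$ or $4$ with a crossed link;
\item[(B3)] a configuration of excess $4$ whose ties contain a cycle;
\item[(B4)] two disjoint basic configurations at distance at most $2$.
\end{itemize}

\begin{lemma}\label{l:count}
We have $\E[B_n]\le\ell^Cn\la^{-a-1/2}$.
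\end{lemma}

\begin{proof}
Take a configuration with $m$ groups and excess $j\le5$. Choose one point in each group, and place these points successively along a spanning tree of ties. Then place the other $j$ points. The expected number of such configurations is at most
\[
Cn(\la\delta)^{m-1}(\la\delta^d)^j\le\ell^Cn\la^{-(d-1)j}.
\]
If there is a crossed link, include it in the tree, with $x_1,x_2$ as the chosen points. Lemma \ref{l:cross} then restricts one coordinate of each of $x_2,y_1,y_2$ to a range $C\delta^2$ instead of $C\delta$. This gains a factor $C\delta^3$.

If there is a cycle, include all but one of its ties in the tree. By Lemma \ref{l:sphere}, a triangle gains a factor $C\delta$. A cycle $z_1z_2z_3z_4$ gains a factor $C\delta^{1/2}$. Indeed, given $z_1,z_2,z_3$, the probability of the last tie is at most $C(\delta/|z_1-z_3|)^{1/2}$, and $|z_1-z_3|^{-1/2}$ has bounded mean over the directions of the first two steps.

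Up to a factor $\ell^C$, the four expected counts are therefore at most $n\la^{-b}$ with
\[
b=5d-5,\qquad b=3d,\qquad b=4d-\tfrac72,\qquad b=2a-1,
\]
respectively. For the last of these, each basic configuration contributes $\ell^Cn\la^{-a}$, and their proximity contributes $C\la/n$. All four exponents are at least $a+1/2$ for every $d\ge2$.
\end{proof}

Now let $v$ be a clustered null vector. Its clusters have sum zero, so they are groups. By \eqref{e:uv}, for $p$ in a cluster $P$,
\begin{equation}\label{e:serve}
0\ne v_p=\sum_{P'\text{ linked to }P}\ \sum_{p'\in P':\,p'\sim p}v_{p'} .
\end{equation}
We say that the link $PP'$ \emph{serves} $p$ if the corresponding inner sum is non-zero. In that case $p$ is adjacent to some but not all points of $P'$. By \eqref{e:serve}, every point of $\supp v$ is served by some link. A \emph{pattern} is a component of the graph whose vertices are the clusters and whose edges are the links.

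\begin{lemma}\label{l:class}
A pattern of excess at most $4$ is of type (B2), or is of type (B3), or is a basic configuration whose points form a motif.
\end{lemma}

\begin{proof}
The pattern has $m\ge2$ clusters. If it has a crossed link, then either its excess is $2$ and it is a 4-motif, or it is of type (B2). So assume that no link is crossed. Then in every link $PP'$, the neighbourhoods in $P'$ of the points of $P$ are nested.

Suppose that the links form a tree, and let $P$ be a leaf attached to $P'$. Every point of $P$ is served by $PP'$, so the nested neighbourhoods are all non-empty and proper. Thus $P'$ has a point adjacent to all of $P$ and a point adjacent to none of $P$. Neither of these points is served by $PP'$. Also $v$ is not constant on $P$, so there are at least two distinct neighbourhoods, and hence $\#P'\ge3$.

If $m=2$, some point is not served at all, which is impossible. If $m=3$, each of the two links fails to serve two points of the middle cluster, so that cluster has at least four points and the excess is at least $5$. If $m\ge4$, the excess is at least $m+1\ge5$. So the links contain a cycle.

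If the excess is $4$, the pattern is of type (B3). Otherwise it consists of three mutually linked clusters of size two. Each link has one edge, or three edges, or two edges with a common endpoint, and in each case it serves exactly two points. So each of the six points is served exactly once. A link with two edges would then give equal values to the two points of a cluster, which is impossible. Hence each link has a single edge or a single non-edge, and this joins the two points that it serves. Label these points $y_i,x_{i+1}$, and define $\chi_i$ as in Definition \ref{d:motif}. Then \eqref{e:serve} gives $v_{x_{i+1}}=\chi_iv_{y_i}=-\chi_iv_{x_i}$. Going round the cycle yields $\chi_1\chi_2\chi_3=-1$, so we have a 6-motif.
\end{proof}

\begin{proposition}\label{p:upper}
If every null vector of $\X_n$ is clustered, then $D_n\le N_n+\ell^6B_n$.
\end{proposition}

\begin{proof}
Choose a null vector whose support $H$ contains the supports of all the others, and consider its patterns. Call a pattern \emph{simple} if it has excess at most $4$, is a basic configuration forming a motif, and is at distance more than $2$ from the rest of $H$.

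No point of $\T$ is within distance $1$ of both a simple pattern and the rest of $H$. So the restriction of any null vector to a simple pattern is again null. Being clustered, it has sum zero on each pair. The equations \eqref{e:serve} then make it a multiple of the vector of the motif. In particular, a simple pattern is an obstruction. It meets no other obstruction, since every obstruction lies in $H$ and has diameter less than $2$, and no motif contains another. Therefore $D_n$ is at most $N_n$ plus the number of points in patterns that are not simple.

Let $x$ be such a point. We claim that $x$ is within distance $5$ of an object counted by $B_n$. If the pattern of $x$ has excess at least $5$, start from the cluster of $x$ and add linked clusters until the excess is at least $5$. Discarding points from the last cluster gives a configuration of type (B1). If the excess is at most $4$, then by Lemma \ref{l:class} the pattern is of type (B2) or (B3), or it is a basic motif within distance $2$ of another pattern. In the last case, either the other pattern is also basic and we have type (B4), or the preceding cases apply to it. This proves the claim. In each case the object can be chosen so that a marked point of it is within distance $10$ of $x$, for any fixed rule of marking. Each ball of radius $10$ contains at most $\ell^6$ points of $H$, so the result follows.
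\end{proof}

\section{Proof of the limit theorems}\label{s:dense}

\subsection{Non-existence of dense null vectors}

\begin{proposition}\label{p:nodense}
With high probability, $\X_n$ has no dense null vector.
\end{proposition}

\begin{proof}
Write $X_j=Y_j+U_j$, with all these variables independent. Here $Y_j$ is uniform in $\T$, while $U_j=o$ for $j\le n/2$ and $U_j$ is uniform in $B(o,1/\la)$ for $j>n/2$. Call two indices $i,j$ \emph{borderline} if $\big||Y_i-Y_j|-1\big|\le2/\la$. If they are not borderline, the entry $(A_n)_{ij}$ is determined by $Y=(Y_j)$.

Fix an integer $s\ge2$ and a small constant $\kappa=\kappa(s)>0$. Call $i\le n/2$ a \emph{hub} if exactly $s$ indices, its \emph{leaves}, are borderline with it, and the following conditions hold.
\begin{itemize}
\item Each leaf $j$ exceeds $n/2$ and is borderline with no index other than $i$.
\item Distinct leaves $j,k$ satisfy $\kappa\le|Y_j-Y_k|\le1$.
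\item Each leaf $j$ satisfies $\big||Y_i-Y_j|-1\big|\le c_1/\la$. Here $c_1=c_1(d)>0$ is so small that this implies $\PP[X_i\sim X_j\mid Y]\in[1/4,3/4]$ for large $n$.
\end{itemize}
The number $M$ of hubs is a function of $Y$.

\emph{Step 1: there are many hubs.} Given $Y_i$, we can choose $s$ patches of the thin shell about $S(Y_i)$, each of volume $c(s)/\la$, such that one leaf in each patch satisfies the distance conditions. The shells that the other points must avoid have total volume at most $C(s+1)/\la$. So $i$ is a hub with probability at least $c(s)>0$.

Resampling $Y_j$ can change the status only of indices within two steps of $j$ in the old or new borderline graph. The number of these has bounded second moment, because any given tree with $k$ edges is present with probability at most $(C/n)^k$. The Efron--Stein inequality gives $\operatorname{Var}M=O(n)$. So $M\ge c(s)n$ with high probability.

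\emph{Step 2: favourable hubs are rarely in the support.} For a hub $i$, let $A'$ be the matrix $A_n$ with row and column $i$ deleted. Let $G$ be the Moore--Penrose inverse of $A'$, and let $\mathbf a$ be the deleted column without its diagonal entry. Suppose that some null vector of $A_n$ equals $1$ at $i$, and call its remaining part $v'$. Then $A'v'=-\mathbf a$ and $\mathbf a\cdot v'=0$. Consequently
\begin{equation}\label{e:schur}
\mathbf a\perp\ker A',\qquad \mathbf a\cdot G\mathbf a=0 .
\end{equation}
Call the hub \emph{favourable} if some vector in $\ker A'$ is non-zero at all its leaves, or if $G_{jk}\ne0$ for all distinct leaves $j,k$.

Condition on $Y$ and on the $U_j$ for which $j$ is not a leaf of $i$. This determines $A'$, and it determines $\mathbf a$ apart from $s$ independent Bernoulli entries with parameters in $[1/4,3/4]$. For a favourable hub, Lemma \ref{l:LO} shows that \eqref{e:schur} has conditional probability at most $Cs^{-1/8}$. Let $M'$ be the number of favourable hubs that lie in the support of some null vector. Then
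\begin{equation}\label{e:Mprime}
\E[M'\mid Y]\le Cs^{-1/8}M .
\end{equation}

\emph{Step 3: almost all hubs are favourable.} Fix $i\le n/2$ and condition on $(Y_j,U_j)_{j\ne i}$. With probability $1-o(1)$, the conclusions of Theorem \ref{t:dich} and Lemma \ref{l:reg} hold for the $n-1$ points $X_j$, $j\ne i$. Assume that they do. Among the ordered couples $(j,k)$ of distinct indices with $|X_j-X_k|\le2$, we shall declare $o(n\la)$ to be \emph{poor}. This will be done so that an unfavourable hub $i$ must have two leaves forming a poor couple.

If $A'$ has a dense null vector $v$, declare $(j,k)$ poor when $v_j=0$. By (R1) there are $o(n\la)$ such couples.

Otherwise all null vectors of $A'$ are clustered. Call $j$ \emph{exceptional} if $X_j$ has another sample point within distance $\delta$, or if its distance from some point with this property lies in $[1-\delta,1+\delta]$. By (R2) and (R3), there are at most $\ell^Cn/\la=o(n)$ exceptional indices.

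Suppose that $j$ is not exceptional. Then every clustered vector vanishes at $j$. Hence the $j$th coordinate vector is orthogonal to $\ker A'$, and it equals $A'v$, where $v$ is the $j$th column of $G$. So $v$ is almost null. If $v$ were clustered, then \eqref{e:uv} would give $u_v(X_j)=1$. But each cluster would lie entirely inside or entirely outside $B(X_j,1)$, which gives $u_v(X_j)=0$. Therefore $v$ is dense. Declare $(j,k)$ poor if $j$ is exceptional or $G_{kj}=0$. Again there are $o(n\la)$ such couples.

If $\kappa\le|Y_j-Y_k|\le1$, then by Lemma \ref{l:sphere} the probability that $i$ is borderline with both $j$ and $k$ is at most $C(\kappa)\la^{-2}L^{-d}=C(\kappa)/(n\la)$. Summing over poor couples, we see that $i$ is an unfavourable hub with probability $o(1)$. So with high probability there are $o(n)$ unfavourable hubs.

\emph{Conclusion.} A dense null vector vanishes at $o(n)$ indices. By Steps 1 and 3, outside an event of probability $o(1)$, its existence implies $M'\ge M/2>0$. By \eqref{e:Mprime}, this has probability at most $Cs^{-1/8}$. Since $s$ is arbitrary, the proposition follows.
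\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{t:nullity}]
Let $\mathcal E_n$ be the event that every null vector is clustered. By Theorem \ref{t:dich} and Proposition \ref{p:nodense}, $\PP[\mathcal E_n]\to1$. By Proposition \ref{p:upper} and Lemma \ref{l:count},
\[
\E[(D_n-N_n)\one_{\mathcal E_n}]\le\ell^Cn\la^{-a-1/2}=O(\mu_n\la^{-1/4}),
\]
provided that $C_0$ is large enough. If $\mu_n\to\infty$, then Proposition \ref{p:moments} and Chebyshev's inequality give $N_n/\mu_n\to1$ in probability. The same then holds for $D_n/\mu_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
(a) Passing to subsequences, we may assume that $\la\to\infty$ or that $\la$ is bounded. In the first case $D_n\ge N_n$, and $N_n/\mu_n\to1$ in probability by Proposition \ref{p:moments}, which does not require \eqref{e:polylog}. In the second case, a given vertex is isolated with probability $e^{-\theta_d\la}+o(1)$, and two given vertices are both isolated with probability $e^{-2\theta_d\la}+o(1)$. So the number of zero rows of $A_n$ tends to infinity in probability.

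(b) Here $\la\ge cn^{1/a}$ for some $c=c(d,\mu)>0$, so \eqref{e:polylog} holds. Theorem \ref{t:nullity} gives $\PP[D_n\ne N_n]\to0$. If $\mu=0$, then $\E[N_n]\to0$. If $\mu>0$, then Proposition \ref{p:moments} gives $\E[(N_n)_k]\to\mu^k$ for every $k$, so $N_n$ converges in distribution to a Poisson variable with mean $\mu$.
\end{proof}

\appendix
\section{Index of notation}

\begin{tabular}{ll}
Section 1 & $\X_n$, $r_n$, $\la_n$, $\theta_d$, $A_n$, $D_n$, $c_d'$, $c_d''$, $a$, $\mu_n$\\
Section 2 & $L$, $\T$, $\la$, $S(x)$, $A(\X)$, $u_v$, $Z(v)$, $W(v)$, $N_n$, $\ell$, $\delta$, $\gamma_n$;\\
 & null, almost null, pair, motif, obstruction, clustered, dense\\
Section 3 & $Q$, $Q^\pm$, $\Sigma_\beta(F)$, $b_h$, $\be$, $\sigma$, $\Lambda_t^\pm$, $\cF_\eps$; window, figure\\
Section 5 & $\mathcal Z(Q,\eps)$, $\rk(\X,Q)$\\
Section 6 & $B_n$; group, linked, tied, crossed, excess, basic, pattern\\
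Section 7 & borderline, hub, leaf, favourable
\end{tabular}

\end{document}
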